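\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\title[Manin-Mumford for unitary connections]{A Manin-Mumford theorem for the unitary connections of rank two on a generic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Hod}{M_{\mathrm{Hod}}}
\newcommand{\Dol}{M_{\mathrm{Dol}}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
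\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}

\subjclass[2020]{Primary: 14H60, 14D20 Secondary: 11J81, 32G15, 34M60}

\begin{document}

\begin{abstract}
Corvaja-Masser-Zannier and Jones-Schmidt proved Manin-Mumford theorems for the maximal compact subgroups of certain universal vectorial extensions, that is, for unitary connections of rank one. We prove a non-abelian version. On a generic curve of genus $g\geq 2$, any algebraic family of $SL_2$-connections of dimension at most $3g-3$ contains only finitely many unitary connections whose monodromy is not dihedral. The bound $3g-3$ is optimal. The proof rests on an exact formula for the dimension of the image at infinity of an arbitrary subvariety under the Hitchin map. As a consequence we obtain a sharp inequality of Ax-Schanuel type for families of connections with unitary or real monodromy.
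\end{abstract}

\maketitle

\section{Introduction}

According to the Manin-Mumford conjecture, a theorem of Raynaud \cite{Ra} for abelian varieties and of Hindry \cite{Hi} in general, the torsion points on a subvariety of a commutative algebraic group lie in finitely many cosets contained in that subvariety. Corvaja, Masser and Zannier \cite{CMZ} discovered that in some groups the torsion points can be replaced by their closure, the maximal compact subgroup. They showed that this subgroup has only finitely many points on any curve in the universal vectorial extension $\E(A)$ of an elliptic curve $A$. Jones and Schmidt \cite{JS} went on to treat products $A$ of elliptic curves and subvarieties of at most half the dimension of $\E(A)$. Here the intersection lies in finitely many translates of proper subgroups $\E(B)$.

These are theorems about connections. If $A$ is the Jacobian of a curve $X$, then $\E(A)$ parametrizes the line bundles on $X$ with a holomorphic connection, and its maximal compact subgroup consists of those with unitary monodromy. So the same question can be asked in every rank. But from rank two on the moduli space is no longer a group, and the theorem of Ax on which \cite{JS} rests does not apply. In this article we answer the question in rank two for a generic curve.

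Let $X$ be a smooth projective complex curve of genus $g\geq 2$, with fundamental group $\pi$. We call $X$ \emph{generic} if its point in $\mathcal{M}_g$ lies on no proper subvariety defined over $\Q$. Let $M$ be the moduli space of holomorphic $SL_2$-connections on $X$. It is a quasi-projective variety of dimension $6g-6$. Taking monodromy gives an analytic, but not algebraic, isomorphism from $M$ to the affine variety $M_B$ of characters of representations $\pi\to SL_2(\C)$. We write $C\subset M$ for the set of connections with monodromy in $SU(2)$. It is compact, of real dimension $6g-6$.

The special subvarieties are the following. For a character $\eta:\pi\to\{\pm1\}$ let $D_\eta\subset M$ consist of the connections whose monodromy is, in a suitable basis, diagonal on $\ker\eta$ and antidiagonal elsewhere. We call these connections \emph{dihedral}. They are the direct images of connections of rank one on the double cover $X_\eta\to X$ defined by $\eta$. Thus $D_\eta$ is, up to a finite map, the universal vectorial extension of the Jacobian if $\eta=1$ and of a Prym variety otherwise. Its dimension is $2g$ or $2g-2$ accordingly.

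Our main result is the following.

\begin{thm}\label{main}
Let $X$ be generic and let $V\subset M$ be an algebraic subvariety of dimension at most $3g-3$. Then there are finitely many points $\nabla_1,\dots,\nabla_N$ such that
\[
V\cap C\subset\{\nabla_1,\dots,\nabla_N\}\cup\bigcup_\eta D_\eta,
\]
where $\eta$ runs over the characters for which $\dim(V\cap D_\eta)>\frac12\dim D_\eta$.
\end{thm}

In particular $V\cap C$ is finite whenever $\dim V\leq g-1$.

Both hypotheses are needed. A general complete intersection of dimension $3g-2$ through an irreducible unitary connection meets $C$ in a real surface near that point. And if $X$ is a non-trivial cover of a curve of genus at least two, then the connections pulled back from that curve form a variety of dimension at most $3g-3$ which violates the conclusion.

The theorem comes from a purely algebraic property of $M$. When a connection tends to infinity, a suitable multiple of it converges to a Higgs field, whose determinant is a quadratic differential on $X$. For a subvariety $V$ let $\nu(V)$ be the dimension of the cone of quadratic differentials obtained from $V$ in this way. The precise definition is in Section \ref{background}. We show that $\nu(V)$ is always as large as it can be.

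\begin{thm}\label{nu}
Let $X$ be generic and let $V\subset M$ be irreducible of positive dimension. If $V$ lies in no $D_\eta$, then
\[
\nu(V)=\min\{\dim V,\,3g-3\}.
\]
If $V\subset D_\eta$, then $\nu(V)=\min\{\dim V,\frac12\dim D_\eta\}$.
\end{thm}

As in rank one, finiteness comes with uniformity. Fix a projective embedding of $M$.

\begin{thm}\label{uniform}
The number $N$ in Theorem \ref{main} can be bounded in terms of $X$, the embedding and the degrees of polynomials defining $V$.
\end{thm}

Our arguments apply to the larger set $\cR\subset M$ of connections with real character, that is, with monodromy in $SU(2)$ or in $SL_2(\R)$. They give the following inequality, in which the dimension is unrestricted.

\begin{thm}\label{ax}
Let $X$ be generic and let $U\subset\cR$ be a connected real analytic submanifold of positive dimension which lies in no $D_\eta$. If $V$ is the Zariski closure of $U$ in $M$, then
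\[
\dim V\geq 3g-3+\tfrac12\dim_\R U.
\]
\end{thm}

So away from the dihedral connections and from isolated points, no algebraic subvariety meets $\cR$ in more than the expected dimension. For example, the unitary connections attached by Narasimhan and Seshadri to a real analytic arc of stable bundles either are dihedral or have a Zariski closure of dimension at least $3g-2$.

The closest earlier results in higher rank that we know concern one particular subvariety of half the dimension, the space of opers. Faltings \cite{Fa} proved that it meets $\cR$ in a discrete set. The corresponding statement for $SL_n$ was recently proved by Dimakis and Wentworth \cite{DW}, who also report a proof announced by Etingof. These results hold on every curve, but they rest on a transversality which is special to opers. For the functional transcendence of the monodromy map in rank one see \cite{Si93} and \cite{PT}, and for the wider context see \cite{Si26}. We leave open the case of non-generic curves and that of rank at least three, and unlike \cite{JS} we give no effective bound for $N$.

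From \cite{JS} we take the idea of working in the product of $V$ with its complex conjugate. In place of the group structure we use the fact that, if $\nu(V)<\dim V$, then a universal vectorial extension reappears at the boundary of $V$. It is constructed from the first few WKB periods in the sense of Voros \cite{Vo}, and the cohomology class describing it is of the kind studied by Ueda \cite{Ue}. It leaves room for so few functions of exponential growth that the monodromy of $V$ must satisfy algebraic relations. These are then excluded using Dehn twists and Goldman's flows, an interplay familiar from \cite{PX}, \cite{GX} and \cite{CL}.

The plan of the article is as follows. Section \ref{background} collects what we need about the moduli spaces. In Section \ref{setting} we reduce Theorem \ref{main} to Theorem \ref{nu}. We describe the boundary of $V$ in Section \ref{infinity} and bound the transcendence degree of the monodromy in Section \ref{transcendence}. Theorems \ref{main} and \ref{nu} are proved in Section \ref{proofs}, and the other two theorems in Section \ref{refinement}.

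\section{Connections and their degenerations}\label{background}

Our main sources here are Simpson's papers \cite{Si94} and \cite{Si97}. Subvarieties are closed and are identified with their complex points. Let $K$ be the canonical bundle of $X$, and fix a hermitian product on $\cB=H^0(X,K^2)$.

For $\lambda\in\C$, a \emph{$\lambda$-connection} is a bundle $\cE$ of rank two with trivialized determinant, together with a $\C$-linear map $\nabla:\cE\to\cE\otimes K$ which satisfies $\nabla(fe)=f\nabla e+\lambda e\otimes df$ and induces $\lambda d$ on the determinant. The semistable $\lambda$-connections have a quasi-projective moduli space $\Hod$. It is the quotient, in the sense of geometric invariant theory, of a parameter scheme carrying a universal family. We use the following facts.

\begin{itemize}
\item[(a)] The fibre of $\Hod$ over $\lambda=1$ is $M$, and the fibre over $\lambda=0$ is the moduli space $\Dol$ of Higgs bundles. The Hitchin map $q=-\det\nabla:\Dol\to\cB$ is proper. The group $\G_m$ acts on $\Hod$ by scaling $\nabla$, and $\lambda$ and $q$ have weights one and two.
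\item[(b)] The geometric quotient $\widehat M=(\Hod\setminus q^{-1}(0))/\G_m$ is a compactification of $M$ \cite[Section 11]{Si97}. It is projective \cite[Theorem 3.2]{FeM}.
\item[(c)] By construction $\Hod$ has an ample line bundle whose pull-back to the base of any family $\cE$ is a product of powers of determinants of cohomology of twists $\cE(k)$ by line bundles on $X$.
\item[(d)] A convergent sequence in $\Hod$ has a subsequence which lifts to a convergent sequence of polystable objects in the parameter scheme. This is the properness of the Kempf-Ness set over the quotient \cite{Sch}.
\item[(e)] For every subvariety $\mathcal V\subset\Hod$ there is a proper, surjective and generically finite map $T\to\mathcal V$ induced by a family of $\lambda$-connections over $T$ \cite[Theorem 1.1]{BES}.
\end{itemize}

Let $V\subset M$ be irreducible of positive dimension. We let $\mathcal V$ be the closure of $\G_m\cdot V$ in $\Hod$ and put
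\[
V_0=\mathcal V\cap\Dol,\qquad \nu(V)=\dim q(V_0).
\]
Each component of $V_0$ is stable under $\G_m$ and has the same dimension as $V$.

\begin{lem}\label{trivial}
We have $1\leq\nu(V)\leq\min\{\dim V,3g-3\}$. If $V\subset D_\eta$, then every element of $q(V_0)$ is the square of an anti-invariant holomorphic form on $X_\eta$, and so $\nu(V)\leq\frac12\dim D_\eta$.
\end{lem}

\begin{proof}
As $V$ embeds analytically in the affine variety $M_B$, it is not complete. So $q(V_0)\neq\{0\}$ by (b). The upper bound is clear. A point of $D_\eta$ is the direct image of $\nabla'+\omega$, where $\nabla'$ is a unitary connection of rank one on $X_\eta$ and $\omega$ is an anti-invariant holomorphic form. The $\nabla'$ range over a compact set. So if we divide a sequence tending to infinity by $|\omega|$, a subsequence converges to a Higgs bundle with $q=\lim(\omega/|\omega|)^2$.
\end{proof}

It is convenient to have an approximate Hitchin map on $M$. Cover $\Hod\setminus q^{-1}(0)$ by finitely many $\G_m$-stable affine open sets, and extend $q$ on the $j$-th of them to a regular map $q_j$ of weight two. With a smooth partition of unity $\chi_j$ on $\widehat M$ we put
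\[
h=\sum_j\chi_j\,q_j/\lambda^2:M\to\cB.
\]
Near a boundary point choose $j$ and a linear form $l$ with $l(q_j)\neq0$. The functions $\tau=\lambda^2/l(q_j)$ are local equations of a Cartier divisor $\Delta$ whose support is the boundary. On the reduced boundary, $\cO(\Delta)$ is the pull-back of $\cO(1)$ under the map $[q]$ to $\mathbb P(\cB)$. Moreover
\begin{align}\label{hlocal}
\tau h=h_0+\sum_k\chi_k f_k,
\end{align}
where $h_0=q_j/l(q_j)$ is holomorphic without zeros and the $f_k=(q_k-q_j)/l(q_j)$ are holomorphic and vanish on the boundary.

Suppose that $\nabla_n\to\infty$ in $M$. By (b) suitable multiples of a subsequence converge in $\Hod\setminus q^{-1}(0)$. After rescaling we may take these multiples to be $\lambda_n\nabla_n$ with $\lambda_n=|h(\nabla_n)|^{-1/2}\to0$. The limit is then a Higgs bundle with
\begin{align}\label{hlimit}
q=\lim\lambda_n^2\,h(\nabla_n).
\end{align}

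\section{Setting for the proof of Theorem \ref{main}}\label{setting}

In this section $X$ is arbitrary. The passage from Theorem \ref{nu} to Theorem \ref{main} is provided by the following proposition.

\begin{prop}\label{isolated}
Let $V\subset M$ be irreducible with $\nu(V)=\dim V\geq 1$. Then outside a proper subvariety of $V$ every point of $V\cap\cR$ is isolated.
\end{prop}

We first compare $h$ with complex conjugation.

\begin{lem}\label{conjugate}
Suppose that $\nabla_n\to\infty$ in $M$ and that the character of $\nabla_n'$ is the complex conjugate of that of $\nabla_n$. Then $|h(\nabla_n)-h(\nabla'_n)|=o(|h(\nabla_n)|)$.
\end{lem}

\begin{proof}
We may pass to subsequences. Note that $\nabla_n'\to\infty$ too. Let $\lambda_n,q$ and $\lambda_n',q'$ be as in \eqref{hlimit}. By (d) we can represent both sequences by semisimple connections in such a way that, in local frames, the transition matrices and the matrices of $\lambda_n\nabla_n$ and $\lambda_n'\nabla_n'$ converge. We give the bundles $\cE_n$ and $\cE_n'$ convergent hermitian metrics.

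Near a point where $q\neq0$ use the coordinate $z=\int\sqrt q$. In a suitable frame
\[
\lambda_n\nabla_n=\lambda_nd+\begin{pmatrix}a&b\\c&-a\end{pmatrix}dz
\]
with $a\to1$ and $b,c\to0$. The line spanned by $(1,u)$ is invariant if and only if
\begin{align}\label{riccati}
\lambda u'=2au+bu^2-c,
\end{align}
here with $\lambda=\lambda_n$. Take a small square with a horizontal diagonal, and solve this equation along the segments issuing from the right-hand vertex, with $u=0$ at that vertex. On these segments the linear term makes $|u|$ decrease, so $u=o(1)$ on the whole square. The left-hand vertex gives in the same way an invariant line spanned by $(o(1),1)$. Hence $\nabla_n$ has a fundamental matrix
\begin{align}\label{wkb}
P_n\diag(e^{-\phi_n},e^{\phi_n}),\qquad P_n^{\pm1}=O(1),\quad\lambda_nd\phi_n\to\sqrt q.
\end{align}
The same applies to $\nabla_n'$.

Since the monodromy representations are semisimple, there is a flat isomorphism $J_n:\overline{\cE_n'}\to\cE_n$. We scale it so that $\max|J_n|=1$. Put $\mu_n=\min\{\lambda_n,\lambda_n'\}$ and suppose that $\mu_n/\lambda_n\to\kappa$ and $\mu_n/\lambda_n'\to\kappa'$. The functions $\mu_n\log|J_n|$ on $X$ are uniformly Lipschitz, so we may assume that they converge to a function $v$. By \eqref{wkb}, away from the zeros of $qq'$ we have locally
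\[
v=\max_{\pm,\pm}\Big(c_{\pm\pm}+\re\int\big(\pm\kappa\sqrt q\pm\kappa'\sqrt{q'}\big)\Big)
\]
with constants $c_{\pm\pm}\in[-\infty,\infty)$. So $v$ is continuous on $X$ and subharmonic outside a finite set. It is therefore subharmonic, and hence constant. Then one of the four harmonic functions is constant, so $\kappa^2q=\kappa'^2q'$. As $|q|=|q'|=1$ and $\max\{\kappa,\kappa'\}=1$, we get $\kappa=\kappa'=1$ and $q=q'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{isolated}]
Let $\widehat V$ be a projective resolution of the closure of $V$ in $\widehat M$ on which the boundary is a simple normal crossings divisor, and let $V^\circ$ be the preimage of $V$. We write $\Delta$ and $h$ also for their pull-backs. The divisor $\Delta$ is effective and restricts to $[q]^*\cO(1)$ on each of its components. So it is nef. Since $\nu(V)=\dim V$, the map $[q]$ is generically finite on some component, and so $\Delta^{\dim V}>0$. Thus $\Delta$ is big, and $j\Delta-A$ is linearly equivalent to an effective divisor for some $j>0$ and some ample $A$ \cite[2.2.7 and 2.2.16]{La}. The logarithm of the norm of the corresponding section of $A^{-1}$ on $V^\circ$ is a function $\varphi$ with
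\[
\varphi\leq j\log(1+|h|)+O(1).
\]
It is finite outside a proper subvariety, and there its Levi form on a tangent vector $v$ is at least $|v|^2$, for a suitable K\"ahler metric on $\widehat V$.

Let $Z\subset V^\circ\times\overline{V^\circ}$ be the set of pairs $(x,x')$ with conjugate characters, where the bar denotes the conjugate complex structure. This is a closed complex analytic subset. By Lemma \ref{conjugate}, at infinity on $Z$ we have
\[
\langle h(x),h(x')\rangle=(1+o(1))\,|h(x)|^2.
\]
Let $e$ be the largest multiplicity in $\Delta$ and put $\alpha=1/(3e)$. Using a cut-off we find a smooth function $\Psi_0$ on a neighbourhood of $Z$ which equals $-\re\langle h(x),h(x')\rangle^\alpha$ outside a compact set.

We estimate its Levi form at the points of $Z$ near a limit point at infinity. Both coordinates of this limit point are on the boundary, and they have the same image under $[q]$. Let $z_k$ run over the local coordinates defining the boundary components in either factor. Let $\sigma$ be a reduced local equation of the boundary, and let a prime denote evaluation at $x'$. By \eqref{hlocal},
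\[
\langle h,h'\rangle^\alpha=f\cdot(1+\sigma k_1+\overline{\sigma'}k_2),
\]
where $f$ is a branch of the holomorphic function $(\langle h_0,h_0'\rangle/\tau\overline{\tau'})^\alpha$ and $k_1,k_2$ are smooth up to the boundary. On $Z$ we have $|\tau|\asymp|\tau'|$. Also $|\sigma|^e\ll|\tau|$ and $|\tau|\ll|z_k|$. So $|f\sigma|\ll|\tau|^\alpha$ and
\[
|d(f\sigma)(v)|\ll|v|+\sum_k|z_k|^{\alpha-1}|dz_k(v)|,
\]
and similarly for $f\overline{\sigma'}$. Since $\partial\bar\partial(f\sigma k_1)=d(f\sigma)\wedge\bar\partial k_1+f\sigma\,\partial\bar\partial k_1$, the Levi form of $\Psi_0$ is at least
\[
-O(|v|^2)-\sum_k|z_k|^{2\alpha-2}|dz_k(v)|^2.
\]
Let $\Psi_1$ be the sum of the $2\alpha$-th powers of smooth norms of the equations of all the boundary components in both factors. It is bounded, and its Levi form is at least a positive multiple of $\sum|z_k|^{2\alpha-2}|dz_k(v)|^2$, up to $O(|v|^2)$. So for suitable constants $c_1,c_2>0$ the function
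\[
\Psi=\Psi_0+c_1\Psi_1+c_2\big(\varphi(x)+\varphi(x')\big)
\]
is strictly plurisubharmonic near every point of $Z$ at which it is finite. It tends to $-\infty$ at infinity on $Z$. By the maximum principle, $\Psi=-\infty$ on every irreducible component of $Z$ of positive dimension.

The preimage of $V\cap\cR$ in $V^\circ$ embeds diagonally in $Z$. So its points with $\varphi>-\infty$ are isolated, and the proposition follows.
\end{proof}

\section{Periods at infinity}\label{infinity}

Throughout this section and the next, $V\subset M$ is irreducible and
\[
\dim V=\nu+1,\qquad\text{where }\nu=\nu(V).
\]

We apply (e) to $\mathcal V$, resolve singularities, and use semistable reduction \cite[Chapter II]{KKMS} at $\lambda=0$. We obtain a smooth quasi-projective variety $T$ of dimension $\nu+2$, a family $(\cE,\nabla)$ of $\lambda$-connections over $T$, and a function $t$ with $\lambda=t^m$. The divisor $E=\{t=0\}$ is reduced with simple normal crossings, and $E\to V_0$ is proper and surjective. For small $t\neq0$ the map $\nabla\mapsto\nabla/\lambda$ sends each component of the fibre $T_t$ dominantly to $V$.

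Let $\overline Q$ be a component of $q(V_0)$ of dimension $\nu$. It is a cone. Let $Q$ be a small ball in $\overline Q$ around a general point $q_0$, which we shrink when necessary. The map $q:E\to\cB$ is proper, and over $Q$ it is smooth on every stratum of $E$. So its fibres over $Q$ form a topologically trivial family of nodal curves. We choose a connected component $(F_q)_{q\in Q}$ of this family whose members are not contracted in $\Dol$. Any $\nu$ local functions $s$ on $T$ which restrict to coordinates of $Q$ can be completed to local coordinates
\begin{align}\label{charts}
(y,y',s)\quad\text{with}\quad t=y'\quad\text{or}\quad t=yy'.
\end{align}

For $q\neq0$ let $\Sigma_q\to X$ be the smooth, possibly disconnected, double cover on which $\sqrt q$ is a holomorphic form. A superscript minus denotes the anti-invariant part of its homology or cohomology. The orders of the zeros of $q$ are constant on $Q$. We remove from $X$ small closed discs around the zeros of $q_0$. Over the remainder all the $\Sigma_q$ with $q\in Q$ restrict to the same open surface $\Sigma^\circ$, and their first cohomology groups are identified with a fixed subgroup of that of $\Sigma^\circ$. Put
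\[
a(q)=[\sqrt q\,]\in H^1(\Sigma_q,\C)^-\subset H^1(\Sigma^\circ,\C).
\]
A tangent vector $\dot q$ of $Q$ vanishes to order at least $n-1$ at a zero of order $n$. So $\dot q/2\sqrt q$ is holomorphic on $\Sigma_q$. Hence $a$ is an immersion, and the image $\Theta_q$ of its differential satisfies
\[
a(q)\in\Theta_q\subset H^{1,0}(\Sigma_q)^-.
\]
We choose a linear map $\ell:H^1(\Sigma^\circ,\C)\to\C^\nu$ such that $s=\ell\circ a$ is a system of coordinates on $Q$.

We now extend $a$ off $E$. Over $\Sigma^\circ\times E$ the Higgs field has an eigenline with eigenvalue $\sqrt q$. This extends uniquely to a $\nabla$-invariant line subbundle $L$ modulo $t^{m+1}$, because in a frame of eigenvectors equation \eqref{riccati} can be solved uniquely, order by order in $t$. Cover $F_{q_0}$ by finitely many small polydiscs $U_i\subset T$. The space $\Sigma^\circ\times(U_i\cap\{t^{m+1}=0\})$ is Stein and has no second cohomology, so $L$ is trivial on it. In a trivialization the $\lambda$-connection on $L$ is given by a relative one-form. Let
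\[
A_i:U_i\to H^1(\Sigma^\circ,\C)
\]
be a holomorphic lift of its cohomology class. Then $A_i=a(q)$ on $E$. Changing the trivialization by a unit $f$ adds $\lambda\,d\log f$ to the form. Therefore
\begin{align}\label{jump}
A_j-A_i\equiv2\pi\ii\,\lambda\,n_{ij}\pmod{t^{m+1}}
\end{align}
with a locally constant cocycle $n_{ij}$ with values in $H^1(\Sigma^\circ,\Z)$. Its class is a homomorphism $H_1(F_q,\Z)\to H^1(\Sigma^\circ,\Z)$, whose image $\Lambda$ does not depend on $q$. Modifying $n_{ij}$ by a coboundary, and the $A_i$ accordingly, we may assume that $n_{ij}\in\Lambda$.

Put $s_i=\ell(A_i)$. There are holomorphic maps $G$ and $u_i$ with
\begin{align}\label{expansion}
A_i=G(s_i,t)+\lambda u_i,\qquad G(s,0)=a(s).
\end{align}
Indeed, suppose that we have such an expression with $t^k$ in place of $\lambda$, where $k<m$. By \eqref{jump} the $u_i$ agree on $E$. As the $F_q$ are compact and connected, they define a function on $Q$, which can be absorbed in $G$. This raises $k$ by one. Substituting \eqref{expansion} in \eqref{jump}, we find that on $F_q$
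\begin{align}\label{cocycle}
2\pi\ii\,n_{ij}=da_q(2\pi\ii\,\ell n_{ij})+u_j-u_i.
\end{align}

Let $W_q\subset\Lambda_\C$ be the subspace such that a linear form $\gamma$ on $H^1(\Sigma^\circ,\C)$ vanishes on $W_q$ exactly when the cocycle $\gamma(n_{ij})$ is trivial in $H^1(F_q,\cO)$.

\begin{lem}\label{hodge}
We have $W_q\subset\Theta_q$ and $\Lambda_\C=W_q\oplus\overline{W_q}$. Thus $\Lambda$ is a Hodge substructure of $H^1(\Sigma_q)^-$ for every $q\in Q$.
\end{lem}

\begin{proof}
The inclusion follows from \eqref{cocycle}, and it implies that $W_q\cap\overline{W_q}=0$. Suppose that a real form $\gamma$ vanishes on $W_q$, so that $\gamma(n_{ij})=f_j-f_i$ with $f_i$ holomorphic. The imaginary parts of the $f_i$ define a harmonic function on $F_q$, which must be constant. So the $f_i$ are locally constant and $\gamma$ vanishes on $\Lambda$.
\end{proof}

\begin{lem}\label{nonzero}
We have $\Lambda\neq0$.
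\end{lem}

\begin{proof}
Let $\mathcal L$ be the pull-back to $T$ of the ample bundle in (c). It has positive degree on $F_{q_0}$. Since $\det\cE$ is trivial, Grothendieck-Riemann-Roch shows that $c_1(\mathcal L)\in H^1(T,\Omega^1_T)$ is a multiple of the direct image of $\mathrm{ch}_2(\cE)$. Write the Atiyah class of $\cE$ as $\mathrm{at}_X+\mathrm{at}_T$, according to the splitting of $\Omega^1_{X\times T}$. The direct image is then a multiple of that of $\tr(\mathrm{at}_X\cup\mathrm{at}_T)$. The existence of a $\lambda$-connection along $X$ means that $\lambda\,\mathrm{at}_X=0$. Therefore $\lambda\,c_1(\mathcal L)=0$.

Suppose that $\Lambda=0$. Then the $s_i$ agree modulo $t^{m+1}$. By \eqref{charts} the equations $s_i=s(q_0)$ and $t^{m+1}=0$ define a flat deformation $F'$ of $F_{q_0}$ over the ring $\C[t]/(t^{m+1})$. Let $\omega$ be its relative dualizing sheaf. Restriction followed by the trace gives a $\C[t]$-linear map
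\[
H^1(T,\Omega^1_T)\to H^1(F',\omega)\to\C[t]/(t^{m+1})
\]
which sends $c_1(\mathcal L)$ to the degree of $\mathcal L$ on $F_{q_0}$. As $\lambda=t^m$ is non-zero in this ring, the degree vanishes. This is a contradiction.
\end{proof}

For almost all curves these two lemmas determine $\Lambda_\Q$. Recall that the pairs $(X,q)$ with $X$ marked and with zeros of prescribed orders form complex manifolds. Local coordinates on them are given by the periods of $\sqrt q$ on $H_1(\Sigma_q,Z_q;\Q)^-$, where $Z_q$ is the preimage of the set of zeros \cite{Ve}. Fix countably many such charts covering all these manifolds, and call a submanifold of a chart \emph{linear} if it is defined by homogeneous linear equations over $\Q$. We call $X$ \emph{regular} if, for each marking, it is a regular value of the projection from every linear submanifold to Teichm\"uller space. By Sard's theorem almost every curve is regular. For such a curve a linear submanifold of dimension $e$ meets $\cB$ in a possibly empty manifold of dimension $e-(3g-3)$.

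\begin{prop}\label{full}
If $X$ is regular, then $W_q=\Theta_q=H^{1,0}(\Sigma_q)^-$ for $q\in Q$.
\end{prop}

\begin{proof}
Let $b=\dim W_q\geq1$ and $p=\dim H^{1,0}(\Sigma_q)^-$. By Lemma \ref{hodge} it suffices to show that $b\geq p$. Let $k$ be the number of zeros of even order of $q\in Q$. Put $\varepsilon=1$ if $\Sigma_q$ is disconnected and $\varepsilon=0$ otherwise. There are at most $4g-4-2k$ branch points, so
\begin{align}\label{prym}
p\leq3g-3-k+\varepsilon.
\end{align}

Write $a=a'+a''$, with $a'\in\Lambda_\C$ and $a''$ orthogonal to $\Lambda$ for the intersection form. Since $W_q\subset\Theta_q\subset H^{1,0}$, the differential of $a'$ has image $W_q$. So $a'$ is locally a submersion onto a manifold of dimension $b$ with tangent spaces $W_q$. In particular the Hodge structure on $\Lambda$ is locally constant along the fibres of $a'$.

These fibres are algebraic. Indeed, there is a finite \'etale cover $Q'$ of a Zariski open subset $Q^\circ\subset\overline Q$ over which $\Lambda$ defines a polarized abelian scheme with level structure, and $a'$ defines a relative one-form on it. By analytic continuation the preceding paragraph applies everywhere on $Q'$. So the fibres of $a'$ are locally those of the morphism from $Q'$ to the moduli space of polarized abelian varieties with level structure and a one-form.

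Let $Y$ be a connected component of a fibre on which $a'\neq0$, and let $\overline Y$ be the closure of its image in $\cB$. On $Y$ the Hodge norm $\|a'\|$ is constant. With a suitable normalization,
\[
\psi=\|a''\|^2=\int_X|q|-\|a'\|^2,
\]
and so $\psi$ extends to a proper Lipschitz function on $\overline Y$, which is comparable to $|q|$ at infinity. The vector $a''=a-a'$ lies in $\Theta_q$ and defines a vector field tangent to $Y$. Its flow for the complex time $z$ multiplies $a''$ by $e^z$, and hence $\psi$ by $|e^z|^2$.

We claim that $\psi$ has a zero on $\overline Y$. Otherwise take a polynomial $f$ which vanishes on $\overline Y\setminus Q^\circ$ but not on $\overline Y$. For small $\epsilon>0$ the function $\log\psi-\epsilon\log|f|$ attains its minimum on a compact subset of $\overline Y\cap\{f\neq0\}$. Choose a point of this subset at which $\psi$ is smallest. On the integral curve through this point the function is harmonic, hence constant, while $\psi$ takes smaller values. This proves the claim.

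Let $q_*$ be a zero of $\psi$. It is not the zero differential, as $a'\neq0$. Choose a holomorphic arc $q(u)$ in $\overline Y$ with $q(0)=q_*$, which lifts to $Y$ for $u\neq0$ and whose zeros are holomorphic in $u$. We let $u$ tend to $0$ through positive values. Take small discs around the zeros of $q_*$, and let $\mathcal D$ be their preimage in $\Sigma=\Sigma_{q(u)}$. By excision we have an exact sequence with rational coefficients
\[
H_1(\Sigma)^-\to H_1(\Sigma_{q_*},Z_{q_*})^-\to H_0(\mathcal D)^-\to H_0(\Sigma)^-\to0.
\]
We write $\gamma\mapsto\gamma_*$ for the first map. A disc contributes to $H_0(\mathcal D)^-$ only if all the zeros of $q(u)$ in it have even order. So the cokernel of this map has dimension at most $k-\varepsilon$.

In each disc order the zeros of $q(u)$ by the real part of a general local coordinate. The order is constant for small $u$. Join consecutive zeros by segments, and join the last one to the boundary of the disc. Each class $\gamma$ is a combination, with constant coefficients, of lifts of these segments and of fixed arcs outside the discs. Therefore $\int_\gamma\sqrt{q(u)}\to\int_{\gamma_*}\sqrt{q_*}$. On the other hand $\|a''\|^2=\psi=O(u)$, whereas by the Schwarz lemma the Hodge norm of $\gamma$ grows at most like a power of $|\log u|$. So $\langle a'',\gamma\rangle\to0$. As $a'$ is constant, we obtain
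\begin{align}\label{periods}
\langle a',\gamma\rangle=\int_{\gamma_*}\sqrt{q_*}\qquad\text{for all }\gamma\in H_1(\Sigma)^-.
\end{align}

The right-hand side therefore vanishes whenever $\gamma$ annihilates $\Lambda$. So $q_*$ lies on a linear submanifold of dimension at most $2b+k-\varepsilon$. By regularity and \eqref{prym}, this meets $\cB$ in dimension at most $2b-p$. Moreover \eqref{periods} expresses $a'$ as a rational linear function of the periods of $q_*$. Letting $Y$ vary, we see that a manifold of dimension $b$ of values of $a'$ is covered by countably many holomorphic images of manifolds of dimension at most $2b-p$. Hence $b\leq 2b-p$.
\end{proof}

\section{Transcendence degree}\label{transcendence}

We keep the notation of Section \ref{infinity} and assume that $X$ is regular. Then $\Lambda$ has rank $2\nu$ and $a$ takes values in $\Lambda_\C$. We replace $A_i$, $G$ and $u_i$ by their images under a real projection to $\Lambda_\C$, keeping the functions $s_i$. We fix a euclidean product on $\Lambda_\R$ and extend it bilinearly. Let $\Gamma\subset\Lambda_\R$ be the lattice dual to $\Lambda$, and choose $\delta>0$ such that every non-zero element of $\Gamma$ has length greater than $2\delta$.

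For $q\in Q$ let $\cT_q$ be the affine bundle over $F_q$ obtained by gluing the sets $(F_q\cap U_i)\times\C^\nu$ by the rule
\[
w_j=w_i+2\pi\ii\,\ell n_{ij}.
\]
By \eqref{cocycle} the functions $z_i=da_q(w_i)+u_i$ satisfy $z_j-z_i=2\pi\ii\,n_{ij}$. They exhibit $\cT_q$ as the pull-back to $F_q$ of $\Lambda_\C/2\pi\ii\Lambda$, which is the universal vectorial extension of the abelian variety $\Lambda_\C/(W_q+2\pi\ii\Lambda)$. Dividing by its maximal compact subgroup gives a map
\[
\Log=\re z_i:\cT_q\to\Lambda_\R.
\]
Since $\Theta_q=W_q$, this is a real affine isomorphism on each fibre of $\cT_q\to F_q$.

\begin{lem}\label{liouville}
Let $f\neq0$ be a holomorphic function on $\cT_q$.
\begin{itemize}
\item[(i)] If $\zeta\in\Lambda_\R$ and $|f|e^{-\langle\zeta,\Log\rangle}$ attains a maximum, then $\zeta\in\Gamma$.
\item[(ii)] If $f=O(e^{\delta|\Log|})$, then $f$ is constant.
\end{itemize}
\end{lem}

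\begin{proof}
In (i) the functions $fe^{-\langle\zeta,z_i\rangle}$ are locally constant and nowhere zero, by the maximum principle on the connected space $\cT_q$. So the cocycle $e^{2\pi\ii\langle\zeta,n_{ij}\rangle}$ is trivial in $H^1(F_q,\C^*)$. This says that $\langle\zeta,\Lambda\rangle\subset\Z$.

For (ii) let $\mathcal S$ be the space of all functions with the given growth. For $f\in\mathcal S\setminus\{0\}$ the function $|f|e^{-2\delta|\Log|}$ attains its maximum. We claim that it does so in a compact set independent of $f$. If not, there are functions $f_n$ with maxima at points $P_n\to\infty$. Translate along the fibres so as to move $P_n$ into the compact set $\{\Log=0\}$, and divide by $f_n(P_n)$. By Montel's theorem a subsequence converges to a function as in (i), with $\zeta=2\delta\lim\Log P_n/|\Log P_n|$. This contradicts the choice of $\delta$. So the norm $\sup|f|e^{-2\delta|\Log|}$ on $\mathcal S$ is equivalent to the supremum norm on a compact set. By Montel's theorem again, $\mathcal S$ has finite dimension.

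The commuting derivations $\partial/\partial w$ along the fibres act on $\mathcal S$. If $f$ is a common eigenvector, then $|f|e^{-\langle\zeta,\Log\rangle}$ is constant on the fibres for some $\zeta$ with $|\zeta|\leq\delta$, and (i) gives $\zeta=0$. So the derivations are nilpotent. A function killed by all of them comes from $F_q$ and is constant. Hence, if $\mathcal S\neq\C$, then $\mathcal S$ contains a function of the form $\chi(w_i)+f_i$, where $\chi\neq0$ is a linear form and $f_i$ is holomorphic on $F_q\cap U_i$. Then $\chi\ell(n_{ij})$ is trivial in $H^1(F_q,\cO)$, so $\chi\ell$ vanishes on $W_q$. But $\ell$ maps $W_q=\Theta_q$ onto $\C^\nu$.
\end{proof}

\begin{prop}\label{count}
The Zariski closure of the image of $V$ in $M_B$ has dimension at most $2\nu$.
\end{prop}

\begin{proof}
Fix finitely many traces generating $\C[M_B]$. Let $\mathcal F$ be the space of functions on $V$ given by polynomials of degree at most $R$ in these traces, and let $D=\dim\mathcal F$. It suffices to show that $D=O(R^{2\nu})$. We regard the elements of $\mathcal F$ as functions on $T\setminus E$, and write $r=1/|\lambda|$.

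Let $\cK$ be a small compact neighbourhood of $F_{q_0}$ in $T$. By \eqref{jump} the maps $\re((A_i-a(q_0))/\lambda)$ agree up to $O(t)$. A partition of unity combines them into a continuous map $x:\cK\setminus E\to\Lambda_\R$. Near $q_0$ and $t=0$ the maps $s\mapsto\re(\theta G(s,t))$ are bi-Lipschitz, uniformly in $t$ and in $\theta$ on the unit circle. So by \eqref{expansion}, for $P\in U_i$ and $P'\in U_j$ in the same set $\cK\cap T_t$ we have
\begin{align}\label{lipschitz}
1+|x(P)-x(P')|\asymp1+r\,|s_i(P)-s_j(P')|.
\end{align}
For the same reason there is $\kappa>0$ such that, as $t\to0$, the set $\{|x|\leq2\kappa r\}$ accumulates only on fibres $F_q$ which lie in the interior of $\cK$. We choose a chart $U\subset\cK$ as in \eqref{charts}, around a smooth point of $F_{q_0}$, on which $|x|\leq\kappa r$.

Fix a large $R$ and a hermitian norm on $\mathcal F$. By Gronwall's inequality there is $c>0$, independent of $R$, such that for small $t$
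\begin{align}\label{upper}
|f|\leq e^{cRr}\|f\|\quad\text{on }\cK\cap T_t\text{ for all }f\in\mathcal F.
\end{align}
The space $\mathcal F$ restricts injectively to $U\cap T_t$. So there are holomorphic sections $\sigma_1(t),\dots,\sigma_D(t)$ of the map $t$ on $U$ for which the evaluation map $\mathcal F\to\C^D$ has a determinant that is not identically zero. This determinant is holomorphic on a punctured disc and has a non-zero Laurent coefficient. So along some sequence $t_n\to0$ it is bounded below by a power of $|t_n|$. By \eqref{upper}, at least half of the singular values of the evaluation map then exceed $\sqrt D\,e^{-2cRr}$ for large $n$. We obtain subspaces $\mathcal F_n\subset\mathcal F$ of dimension at least $D/2$ such that
\begin{align}\label{lower}
\sup_{U\cap T_{t_n}}|f|\geq e^{-2cRr}\|f\|\quad\text{for }f\in\mathcal F_n.
\end{align}

From now on $t=t_n$, so that $r$ depends on $n$. Put $c_1=(c+1)/\kappa^2$ and $\epsilon=c_1R/r$, and consider the weight
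\[
\Phi(x)=\epsilon|x|^2+\delta\dist(x,\Gamma/2\epsilon).
\]
As $R$ is large, the second term is at most $r$. It follows from \eqref{upper} and \eqref{lower} that for $f\in\mathcal F_n\setminus\{0\}$ the maximum of $|f|e^{-\Phi(x)}$ on $\cK\cap T_t$ is attained where $|x|\leq2\kappa r$.

Let $\Gamma_R$ be the set of $\gamma\in\Gamma$ with $|\gamma|\leq8\kappa c_1R$. It has $O(R^{2\nu})$ elements, and we claim that $D\leq2\#\Gamma_R$. Suppose not. For each $\gamma\in\Gamma_R$ let $P_{\gamma,n}$ be a point of $\cK\cap T_t$ minimizing $|x-\gamma/2\epsilon|$. There is a non-zero $f_n\in\mathcal F_n$ vanishing at all these points. Let $P_n$ be a point at which $|f_n|e^{-\Phi(x)}$ is maximal, and scale $f_n$ so that $f_n(P_n)=1$. Write
\[
x(P_n)=\gamma/2\epsilon+v_n,
\]
with $\gamma\in\Gamma$ and $|v_n|$ minimal. Then $\gamma\in\Gamma_R$. Passing to a subsequence, we may assume that $\gamma$ does not depend on $n$ and that $P_n$ converges to a point of some $F_q$. With $\xi=x-x(P_n)$ we have on $\cK\cap T_t$
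\begin{align}\label{bound}
\log|f_n|\leq\langle\gamma+2\epsilon v_n,\xi\rangle+\epsilon|\xi|^2+\delta\big(|\xi+v_n|-|v_n|\big).
\end{align}

We now pass to a limit on $\cT_q$. Let $s_n^*$ be the value at $P_n$ of one of the $s_i$, and put $w_i=(s_i-s_n^*)/\lambda$. By \eqref{jump} we have $w_j=w_i+2\pi\ii\,\ell n_{ij}+O(t)$. By \eqref{lipschitz} and \eqref{bound}, the $f_n$ are uniformly bounded wherever the $w_i$ are bounded. In a chart \eqref{charts} with $t=y'$ they are functions of $(y,w_i)$, and we can apply Montel's theorem. In a chart with $t=yy'$ we first use the Laurent expansion to write $f_n=f_n^+(y,w_i)+f_n^-(y',w_i)$, with both terms uniformly bounded on smaller discs. So a subsequence converges to a holomorphic function $f$ on $\cT_q$. The points $P_n$ converge to a point $P\in\cT_q$ with $f(P)=1$, and by \eqref{expansion} the maps $\xi$ converge to $\Log-\Log P$.

We distinguish two cases. Suppose first that $v_n$ is unbounded. We may assume that $|v_n|\to\infty$, that $v_n/|v_n|\to e$ and that $2\epsilon|v_n|\to\beta\geq0$. Then \eqref{bound} gives
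\[
\log|f|\leq\langle\zeta,\Log-\Log P\rangle,\qquad\zeta=\gamma+(\beta+\delta)e,
\]
with equality at $P$. By Lemma \ref{liouville}(i) we have $\zeta\in\Gamma$. Since $\gamma$ is a lattice point nearest to $\gamma+\beta e$, it follows that $\beta\leq\delta$. So $0<|\zeta-\gamma|\leq2\delta$, contrary to the choice of $\delta$.

Suppose next that $v_n$ is bounded. As $\gamma\in\Gamma$, the functions $fe^{-\langle\gamma,z_i\rangle}$ define a function on $\cT_q$. By \eqref{bound} it is $O(e^{\delta|\Log|})$, so it is constant by Lemma \ref{liouville}(ii). Hence $f$ has no zeros. But $|x(P_{\gamma,n})-x(P_n)|\leq2|v_n|$. So by \eqref{lipschitz} the points $P_{\gamma,n}$ accumulate in $\cT_q$, and their limit is a zero of $f$. This contradiction proves the claim.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{nu}}\label{proofs}

For a subvariety $H\subset M_B$ let $I_R(H)$ be the space of polynomials of degree at most $R$ in our generators which vanish on $H$. The mapping class group acts on $M_B$, and we need the following rigidity property.

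\begin{lem}\label{twists}
Let $H\subset M_B$ be irreducible of positive dimension, and suppose that not all its points are dihedral. If for each $R$ the dimension of $I_R(\phi H)$ is constant as $\phi$ ranges over a fixed subgroup of finite index in the mapping class group, then $H=M_B$.
\end{lem}

\begin{proof}
Let $\rho:\pi\to SL_2(k)$ represent the generic point of $H$, where $k$ is an algebraic closure of $\C(H)$. Call a curve \emph{constant} if its trace under $\rho$ lies in $\C$. By a \emph{system} we mean a standard set of generators $(a_1,b_1,\dots,a_g,b_g)$ of $\pi$, with the relation $\prod[a_i,b_i]=1$, where $[a,b]=aba^{-1}b^{-1}$. Its members are non-separating simple curves. The following moves, applied to consecutive pairs $(a,b)$ and $(a',b')$, take systems to systems:
\begin{align*}
(a,b)&\mapsto(a,ba^{\pm1})\quad\text{or}\quad(ab^{\pm1},b),\\
(a,b,a',b')&\mapsto(a,\,a'^{-1}b,\,e^{-1}a'e,\,b'e),&e&=ba^{-1}b^{-1}a',\\
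(a,b,a',b')&\mapsto(a',\,b',\,e^{-1}ae,\,e^{-1}be),&e&=[a',b'].
\end{align*}
By moves of the first kind, each of $a^{-1}$, $b$ and $ba^{-1}$ can be brought into the position of $a^{-1}$ or of $b$. Moves of the third kind bring any later pair to the $i$-th place without changing the pairs before that place. With the second move we see inductively that every non-empty ordered subproduct of $b_ga_g^{-1}\cdots b_1a_1^{-1}$ belongs to a system. The traces of these products generate $\C[M_B]$ \cite{Ho}. So the traces of the non-separating simple curves generate this ring, and at least one such curve is not constant.

Take a system in which $b_1$ is not constant, and conjugate $\rho$ so that $\rho(b_1)=\diag(\mu,\mu^{-1})$. Let $\rho_z$ be obtained by replacing $\rho(a_1)$ by $\rho(a_1)\diag(z,z^{-1})$. The $n$-th power of the Dehn twist $\phi$ about $b_1$ sends $\rho$ to $\rho_{\mu^n}$. For a polynomial $f$ of degree at most $R$ write $f(\rho_z)=\sum_jf_jz^j$. The $f_j$ lie in a fixed finite-dimensional complex subspace of $k$. Since $\mu\notin\C$, there is a discrete valuation of the field generated by this subspace and $\mu$ which is trivial on $\C$ and non-zero on $\mu$. It is bounded on the non-zero elements of the subspace. So for large $n$ the equation $\sum f_j\mu^{nj}=0$ forces all the $f_j$ to vanish. That is,
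\[
I_R(\phi^nH)\subset\{f:f(\rho_z)=0\text{ for all }z\}\subset I_R(H).
\]
For suitable $n$ the two ends have the same dimension. As $R$ is arbitrary, $H$ is invariant under the twist flow $\rho\mapsto\rho_z$.

Suppose that no non-separating simple curve is constant. Up to a non-zero factor, the vector field of a twist flow is the Hamiltonian vector field of the corresponding trace for Goldman's symplectic form \cite{Go}. A very general point of $H$ is an irreducible character, so $M_B$ is smooth and symplectic there. As the traces generate $\C[M_B]$, these vector fields span the tangent space of $M_B$ at this point. They are tangent to $H$, so $H=M_B$.

It remains to exclude the case in which curves of both kinds occur. If $a_1$ is constant and $b_1$ is not, then $\tr\rho_z(a_1)$ does not depend on $z$, and so
\begin{align}\label{anti}
\rho(a_1)\text{ is antidiagonal in an eigenbasis of }\rho(b_1).
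\end{align}
Any two non-separating simple curves are joined by a chain in which neighbours meet exactly once \cite[Lemma 4.5]{FM}. So there is a system with $a_1$ constant and $b_1$ not. We now omit $\rho$ from the notation and write $a_1=c$ and $b_1=d=\diag(\mu,\mu^{-1})$. Then $c$ is antidiagonal and $[c,d]=d^{-2}$.

Let $x$ be one of $a_i^{-1}$ and $b_i$ with $i\geq2$, in any system beginning with $(c,d)$. We claim that
\begin{align}\label{alternative}
x\text{ is diagonal}\quad\text{or}\quad\tr(xd)=0.
\end{align}
We may assume that $x=a_2^{-1}$. Our moves give, for every $n$, a system beginning with $(cd^n,\,xd\,cd^n)$. The first of these has trace zero. The second has trace $\alpha\mu^n+\beta\mu^{-n}$, with $(\alpha,\beta)\neq0$ unless $x$ is diagonal, and this is not constant for some $n$. Then \eqref{anti} gives $\tr(xd)=0$, proving the claim.

Since $\rho$ is not dihedral, we may assume that $x=a_2^{-1}$ is neither diagonal nor antidiagonal. Then $x_{22}=-\mu^2x_{11}\neq0$, and in particular $\tr x\neq0$. Put $y=b_2$. A move of the first kind replaces $y$ by $yx^{\pm1}$. If $y$ were diagonal, \eqref{alternative} would give $\tr(yxd)=0$, whence $y=\pm1$, and also $\tr(yx^{-1}d)=0$, whence $\tr x\tr d=0$. This is false. So $y$ is not diagonal, and for the same reason neither is $yx$. Thus
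\[
\tr(xd)=\tr(dy)=\tr(dyx)=0,
\]
and these three matrices have square $-1$. It follows that $dy$ conjugates $x$ to $x^{-1}$, and that
\[
[a_2,b_2]=x^{-1}yxy^{-1}=x^{-1}d^{-1}x^{-1}d=-d^2.
\]
Finally let $w$ be one of $a_i^{-1}$ and $b_i$ with $i\geq3$. Our moves replace $y$ by $wy$ without changing $c$, $d$ or $x$. So $dwy$ also conjugates $x$ to $x^{-1}$, and $dwd^{-1}$ commutes with $x$. As $x$ is not scalar, all these $w$ commute with each other. Hence $\prod[a_i,b_i]=d^{-2}\cdot(-d^2)=-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nu}]
Lemma \ref{trivial} gives the upper bounds. Suppose that the relevant one is strict. If $\dim V\geq\nu(V)+2$, we replace $V$ by a general hyperplane section. This does not increase $\nu(V)$, and it preserves the property of lying in no $D_\eta$. So we may assume that $\dim V=\nu(V)+1$.

The statement is invariant under automorphisms of $\C$, and these permute the generic curves transitively. So we may take $X$ to be regular. If $V\subset D_\eta$, then $\Sigma_q=X_\eta$ by Lemma \ref{trivial}, and Proposition \ref{full} gives $\nu(V)=\frac12\dim D_\eta$. This is a contradiction.

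Now suppose that $V$ lies in no $D_\eta$, so that $\nu(V)<3g-3$. We spread out $(X,V)$ to a family $(X_s,V_s)$ with irreducible $V_s$ over a smooth irreducible variety $S$ over $\overline\Q$. For almost every $s\in S(\C)$ the pair $(X_s,V_s)$ is conjugate to $(X,V)$ under an automorphism of $\C$. Since $X$ is generic, $S$ dominates $\mathcal M_g$. So almost every $X_s$ is regular, and the image of $\pi_1(S)$ in the mapping class group has finite index.

On the universal cover $\widetilde S$ the curves are marked, and monodromy gives maps $V_s\to M_B$ which are holomorphic in $s$ \cite{Si94}. Let $H_s$ be the Zariski closure of the image. It is irreducible of positive dimension. For almost every $s$ it is not dihedral and, by Proposition \ref{count},
\[
\dim H_s\leq2\nu(V)<6g-6.
\]
The codimension of $I_R(H_s)$ is the largest size of a non-zero determinant $\det(f_i(x_j))$, with $f_i$ of degree at most $R$ and $x_j\in V_s$. These determinants are holomorphic on the fibre powers of the family over $\widetilde S$, which are connected manifolds once we shrink $S$ and the $V_s$. So the dimension of $I_R(H_s)$ takes its minimal value for almost every $s$. We choose $s$ so that all of this holds on its whole orbit under $\pi_1(S)$. Since $H_{\phi s}=\phi H_s$, Lemma \ref{twists} shows that $H_s=M_B$, a contradiction.
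\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove the following stronger statement.
\begin{itemize}
\item[$(*)$] If $\dim V\leq3g-3$, then every non-isolated point of $V\cap\cR$ lies in some $D_\eta$ with $\dim(V\cap D_\eta)>\frac12\dim D_\eta$.
\end{itemize}
The set $V\cap\cR$ is closed and real analytic, so its isolated points do not accumulate. Since $C$ is compact, $(*)$ implies the theorem.

Let $\mathcal N$ be the set of non-isolated points of $V\cap\cR$. By the same remark, $\mathcal N$ itself has no isolated points. Let $V'$ be an irreducible component of its Zariski closure. The points of $\mathcal N$ lying on no other component are Zariski dense in $V'$, and they are not isolated in $V'\cap\cR$. So $\dim V'\geq1$, and Proposition \ref{isolated} shows that $\nu(V')<\dim V'$. As $\dim V'\leq3g-3$, Theorem \ref{nu} now implies that $V'\subset D_\eta$ and $\dim V'>\frac12\dim D_\eta$ for some $\eta$.
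\end{proof}

\section{Uniformity and a refinement of Theorem \ref{main}}\label{refinement}

\begin{proof}[Proof of Theorem \ref{uniform}]
By $(*)$ we can take $\nabla_1,\dots,\nabla_N$ to be the isolated points of $V\cap C$. The set $C$ is the image of the compact real algebraic set $\mathrm{Hom}(\pi,SU(2))$ under a real analytic map, so it is definable in the o-minimal structure $\R_{\mathrm{an}}$. The subvarieties defined by polynomials of bounded degree form a semialgebraic family. So the sets $V\cap C$ form a definable family, and the number of their connected components is bounded \cite{DM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ax}]
Choose a point $u\in U$ which is not dihedral. It is a non-isolated point of $V\cap\cR$, so by $(*)$ we have $\dim V=3g-3+e$ with $e\geq1$. Suppose that $\dim_\R U>2e$.

The connection $u$ is irreducible, so $M$ is smooth at $u$. As $\cR$ is the fixed locus of an antiholomorphic involution, $T_uU$ is a totally real subspace of $T_uM$. So every real linear map $T_uU\to\C^e$ extends to a complex linear map on $T_uM$, and a general complex linear map $T_uM\to\C^e$ is surjective on $T_uU$. We cut $V$ by $e$ general hyperplanes through $u$. The result has dimension $3g-3$, and near $u$ it meets $U$ in a manifold of dimension $\dim_\R U-2e>0$. This contradicts $(*)$.
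\end{proof}

\end{document}
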